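\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newcommand{\E}{\mathbf{E}\,}
\newcommand{\I}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}

\begin{document}
\title{More than five eighths of the $L$-series of newforms on $\Gamma_1(q)$ do not vanish at the central point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every fixed weight $k\ge2$ and all large primes $q$, at least $62.58\%$ of the newforms on $\Gamma_1(q)$ are shown to have a non-zero central $L$-value. The result is unconditional. The proportions known before were $1/2$, and $5/8$ under the generalized Riemann hypothesis.
\end{abstract}

\section{Introduction}
Our notation is that of \cite{IK}. Fix an integer $k\ge2$. For a prime $q$ let $H_k(q)$ be the set of normalized newforms of weight $k$ on $\Gamma_1(q)$, so that $|H_k(q)|\sim(k-1)q^2/24$. A form $f\in H_k(q)$ has a nebentypus $\chi_f$ modulo $q$, a Fourier series and an $L$-series
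\[
f(z)=\sum_{n=1}^\infty\lambda_f(n)n^{(k-1)/2}e(nz),\qquad L_f(s)=\sum_{n=1}^\infty\frac{\lambda_f(n)}{n^s},
\]
where $e(x)=\exp(2\pi ix)$.

Almost none of these forms are self-dual, so the functional equation does not force a zero at $s=1/2$. One expects that $L_f(1/2)\ne0$ for almost all $f$. In weight $2$ the question governs the Mordell--Weil rank of the Jacobian $J_1(q)$. Derickx and Stoll \cite{DS} give precise conjectures and their consequences for torsion on elliptic curves. Put
\[
\varkappa=1-\frac1{2+2\log(7/5)}=0.62588\ldots
\]
We prove the following two theorems.

\begin{Th}\label{th1}
Let $k\ge2$. As $q\to\infty$ through the primes,
\[
\#\{f\in H_k(q):\ L_f(1/2)\ne0\}\ge(\varkappa-o(1))\,|H_k(q)|.
\]
\end{Th}

\begin{Th}\label{th2}
For prime $q\to\infty$ the Jacobian $J_1(q)$ has a quotient $A$ over $\mathbb Q$ with $A(\mathbb Q)$ finite and $\dim A\ge(\varkappa-o(1))\dim J_1(q)$.
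\end{Th}

Non-vanishing in this family was studied by Djankovi\'c \cite{Dj}. The best unconditional proportion so far is $1/2$, obtained for odd weights in \cite{Half}. Assuming the generalized Riemann hypothesis, Paul \cite{Pa} proved that the proportion is at least $5/8$ when the forms are counted with harmonic weights. Since $\varkappa>5/8$, Theorem \ref{th1} improves both results, and it needs no hypothesis, no harmonic weights and no restriction on $k$. The expected proportion $1$ remains open. For comparison, Iwaniec and Sarnak \cite{IS} obtained $1/4$ of all forms on $\Gamma_0(q)$. For Dirichlet $L$-functions Pratt \cite{Pr} passed the conditional proportion $1/2$ on average over the modulus.

Let $X$ be the central value multiplied by a mollifier of length almost $q$. We compute the mean of $|X|^2$ by a convolution formula, in which Petersson's formula is transformed, one modulus at a time, into a sum over integer matrices. For $\Gamma_0(N)$ such formulas go back to Kuznetsov (see \cite{By}, \cite{IS}), and the case of weight $2$ is due to Bykovskii and Frolenkov \cite{BF}. This mean alone gives the proportion $1/2$.

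The idea of Michel and VanderKam \cite{MV}, developed in \cite{KMN}, amounts to replacing $X$ by $\Re X$. It requires the mean of $X^2$, which we cannot evaluate for so long a mollifier. We use instead the inequality
\[
(\Re X)^2\le(\Re X)^2+(\Im(X-Y))^2,
\]
where $Y$ is a part of $X$. When the right side is expanded, $X^2$ does not occur. The means of $XY$ and $Y^2$ come from the two bilinear estimates of \S4. Harmonic weights are removed by a variant of the method of Kowalski and Michel \cite{KM}.

\section{Auxiliary statements}
Throughout, $q$ is large and $\eps>0$ is arbitrarily small, not necessarily the same at each occurrence. Implied constants depend on $k$, on $\eps$ and on the objects declared fixed. Terms are called negligible if their total contribution is $O(q^{-10})$. We put $\delta_q(a)=1$ if $q\mid a$ and $\delta_q(a)=0$ otherwise.

We drop the index $f$. Then $|\lambda(n)|\le\tau(n)$ by Deligne's theorem, and
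\begin{equation}\label{hecke}
\lambda(m)\lambda(n)=\sum_{h|(m,n)}\chi(h)\lambda(mn/h^2),\qquad
\lambda(n)=\chi(n)\overline{\lambda}(n)\quad(q\nmid n).
\end{equation}
For a function $F$ on $H_k(q)$ put
\[
\E F=\sum_{f\in H_k(q)}\omega_fF(f),\qquad
\omega_f=\frac{2}{q-1}\,\frac{\Gamma(k-1)}{(4\pi)^{k-1}\langle f,f\rangle},
\]
where $\langle f,f\rangle$ is the integral of $|f|^2y^{k-2}$ over a fundamental domain of $\Gamma_0(q)$. Let
\[
w(x)=\frac{(2\pi x)^{k/2}e^{-2\pi x}}{\Gamma(k/2)},\qquad
\Phi(y)=\frac{(2\pi y)^{k/2}}{\Gamma(k/2)}f(iy)=\sum_{r=1}^\infty\frac{\lambda(r)}{\sqrt r}w(ry).
\]
Then $\int_0^\infty w(x)\,dx/x=1$ and
\begin{equation}\label{Phi}
L_f(1/2)=\int_0^\infty\Phi(y)\frac{dy}y,\qquad
\Big|\Phi\Big(\frac1{qy}\Big)\Big|=|\Phi(y)|\ll e^{-y}\quad(y\ge1).
\end{equation}

For a unit $u$ modulo $q$ define
\[
S_u(n,r;qc)=\sum_{\substack{d\bmod qc,\ (d,qc)=1\\ d\equiv u\ (q)}}e\Big(\frac{n\bar d+rd}{qc}\Big).
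\]
Detecting the congruence by additive characters and applying Weil's bound, we get $|S_u(n,r;qc)|\le\tau(qc)(nqc)^{1/2}$. For $q\nmid c$ we have, as in \cite{IL},
\begin{equation}\label{split}
S_u(n,r;qc)=e\Big(\frac{\bar c(\bar un+ur)}q\Big)\sum_{\substack{x\bmod c\\(x,c)=1}}e\Big(\frac{rx+n\overline{xq^2}}c\Big).
\end{equation}
For coprime $qc$ and $d$ let $\gamma\in\Gamma_0(q)$ have bottom row $(qc,d)$, and put
\[
\psi_n(c,d)=\frac{(2\pi ny)^{k/2}}{\Gamma(k/2)}\,\frac{e(n\gamma(iy))}{(d+iqcy)^k}.
\]
For an integer matrix $g=\left(\begin{smallmatrix}a&b\\qc&d\end{smallmatrix}\right)$ of determinant $l>0$ put
\[
K_g=\frac{\Gamma(k)}{\Gamma(k/2)^2}\,\frac{(ly_1y_2)^{k/2}}{\big(ay_1+dy_2+i(qcy_1y_2-b)\big)^k}.
\]

\begin{Le}\label{trace}
Let $n,r,l\le q^4$, $q\nmid unrl$ and $q^{-3}\le y,y_1,y_2\le q^2$. Up to errors $O(q^{-2+\eps})$,
\begin{multline}\label{pet}
\E\chi(u)\overline\lambda(n)\lambda(r)=\delta_{n,r}\big(\delta_q(u-1)+(-1)^k\delta_q(u+1)\big)\\
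+2\pi i^{-k}\sum_{\pm}(\pm1)^k\sum_{1\le c\le q^{100}}\frac{S_{\pm u}(n,r;qc)}{qc}J_{k-1}\Big(\frac{4\pi\sqrt{nr}}{qc}\Big),
\end{multline}
\begin{equation}\label{poin}
\E\chi(u)\overline\lambda(n)\Phi(y)=\frac1{\sqrt n}\sum_{\substack{|c|\le q^{100},\ |d|\le q^{200}\\(c,d)=1,\ d\equiv u\ (q)}}\psi_n(c,d),
\end{equation}
\begin{equation}\label{berg}
\E\chi(u)\overline\lambda(l)\Phi(y_1)\overline{\Phi(y_2)}=\frac1{\sqrt l}\sum_{\det g=l,\ d\equiv u\ (q)}K_g.
\end{equation}
The last sum is truncated: it contains every $g$ with $|c|\le q^{100}$ and none with $|c|>q^{104}$.
\end{Le}

\begin{proof}
First include the oldforms, that is, sum over orthonormal bases of all spaces $S_k(q,\chi)$ with $\chi(-1)=(-1)^k$, chosen among the eigenforms of the $T_l$, $q\nmid l$. Petersson's formula \cite[Proposition 14.5]{IK} and the orthogonality of characters give \eqref{pet} for all $n,r$. Since $J_{k-1}(x)\ll x$, the omitted moduli contribute $O(n\sqrt r\,q^{-49})$. This remains negligible in the summations below.

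Multiply by $r^{(k-1)/2}e(rz)$ and sum over $r$. By the usual computation of the Fourier series of a Poincar\'e series, the modulus $qc$ becomes the part of
\[
n^{(k-1)/2}\sum_{d\equiv u\ (q)}(qcz+d)^{-k}e(n\gamma z)
\]
with lower left entry $\pm qc$. For a given $c$ this converges absolutely, also when $k=2$. Thus we get \eqref{poin}.

Next multiply by $n^{(k-1)/2}e^{-2\pi ny_2}$ and sum over $n$, using
\begin{equation}\label{lip}
\frac{(2\pi)^k}{\Gamma(k)}\sum_{n=1}^\infty n^{k-1}e^{-2\pi nx}=\sum_{b\in\mathbb Z}(x+ib)^{-k}\qquad(\Re x>0).
\end{equation}
This gives a sum over $\gamma\in\Gamma_0(q)$. Apply $T_l$ in the variable $z$ and put $z=iy_1$. Each $g$ is uniquely $\gamma\left(\begin{smallmatrix}\alpha&\beta\\0&\delta\end{smallmatrix}\right)$ with $\alpha\delta=l$, $0\le\beta<\delta$. By \eqref{hecke} this coset carries the character $\chi(u\bar l\alpha)=\chi(u\bar\delta)$, so the lower right entry of $g$ is congruent to $u$. This proves \eqref{berg}.

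There are $O(1)$ oldforms. They are spanned by pairs $f_0(z)$, $q^{k/2}f_0(qz)$, with $f_0$ an eigenform of level one. The two members of a pair have squared norm $\asymp q$ and scalar product $O(\sqrt q)$, and both are $O(y^{-k/2})$. Hence removing the oldforms costs $O(q^{-2+\eps})$.
\end{proof}

Fix an integer $B\ge2$ and put
\[
\Pi=\prod_{p\le B}p,\qquad \gamma_B=\prod_{p>B}\Big(1+\frac1{p(p-1)}\Big),\qquad
\Lambda=\prod_{p\le B}\Big(1-\frac{\lambda(p)}{\sqrt p}+\frac{\chi(p)}p\Big)^{-1}.
\]
For $p\ne q$ the numbers $\lambda(p)$ and $\chi(p)$ are the trace and the determinant of a class in $U(2)$. The irreducible characters of $G=\prod_{p\le B}U(2)$ are the functions
\begin{equation}\label{basis}
F=\chi(u_0)\overline\lambda(l_0),
\end{equation}
where the positive rational $u_0$ and the positive integer $l_0$ are composed of primes $p\le B$. We call their finite linear combinations \emph{local polynomials}. For example, $1/\Lambda$ is one. We write $\I(F)$ for the mean of $F$ over $G$. By \eqref{pet}, $\E F\to\I(F)$ for every fixed local polynomial.

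For $F$ as in \eqref{basis} let $a_0=l_0/u_0$. Put $\theta_F=1$ if $a_0$ and $u_0$ are both integers, and $\theta_F=0$ otherwise. From \eqref{hecke},
\begin{equation}\label{mixed}
\lambda(m_1)\overline\lambda(n_1)=\sum_{hm=m_1,\ hn=n_1}\chi(m)\overline\lambda(mn)\qquad(q\nmid m_1n_1).
\end{equation}
Expanding $|\Lambda|^2$ by this identity and using orthogonality, we find
\begin{equation}\label{local}
\I(F|\Lambda|^2)=\frac{\Pi}{\varphi(\Pi)}\,\frac{\theta_F}{\sqrt{l_0}}.
\end{equation}

\section{The convolution formula}
Fix $0<\eta<1/10$. Define the bounded functions
\[
U(x_1,x_2)=\sum_{t=1}^\infty\frac{w(tx_1)w(tx_2)}t,\qquad
U_0(x_1,x_2)=\int_0^\infty w(tx_1)w(tx_2)\frac{dt}t.
\]

\begin{Le}\label{conv}
Fix $F$ as in \eqref{basis}. Let $m,n\le q^{1-\eta}$ be prime to $\Pi$, and let $q^{-3}\le y_1,y_2\le q^2$. Put $l=l_0mn$, $x_1=a_0ny_1$, $x_2=u_0my_2$ and $x_j^*=l/(qx_j)$. Then
\begin{multline*}
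\E F\chi(m)\overline\lambda(mn)\Phi(y_1)\overline{\Phi(y_2)}\\
=\frac{\theta_F}{\sqrt l}\big(U(x_1,x_2)+U(x_1^*,x_2^*)-U_0(x_1^*,x_2^*)\big)+O(\mathcal R(m,n)),
\end{multline*}
where $\mathcal R$ does not depend on $y_1,y_2$ and $\sum_{m,n}\mathcal R(m,n)(mn)^{-1/2}\ll q^{-\eta+\eps}$.
\end{Le}

\begin{proof}
Apply \eqref{berg} and group the matrices by their diagonal $(a,d)$. Here $a\equiv a_0n$ and $d\equiv u_0m\pmod q$, so $ad\ne0$. We have
\[
|ay_1+dy_2+i(qcy_1y_2-b)|^2=a^2y_1^2+d^2y_2^2+b^2+(qcy_1y_2)^2+2ly_1y_2.
\]
Hence the terms with $|b|>q^{200}$ are negligible, and $K_g\ll l/|ad|$. By the divisor bound, a diagonal with $ad\ne l$ contributes $O(q^\eps l/|ad|)$ to $\sum K_g$.

If $ad=l$, then $bc=0$. Let $a,d>0$, and write for the moment $x_1=ay_1$, $x_2=dy_2$. By \eqref{lip} the matrices with $c=0$ give $U(x_1,x_2)$, and those with $b=0$ give $U(x_1^*,x_2^*)$, up to negligible tails. The diagonal matrix has been counted twice, and it gives $U_0(x_1,x_2)=U_0(x_1^*,x_2^*)$. For $a,d<0$ there is an extra factor $(-1)^k$. So these diagonals also contribute $O(1)=O(l/|ad|)$.

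The diagonal $(a_0n,u_0m)$ is integral exactly when $\theta_F=1$, and it gives the main term. We may therefore take
\[
\mathcal R(m,n)=q^{-2+\eps}+q^\eps\sqrt{mn}\sum\frac1{|ad|},
\]
summing over the other diagonals, with $|ad|\le q^{O(1)}$. If $d\equiv u_0m$ but $d\ne u_0m$, then $|d|\gg q$. The sum of $1/|d|$ over such pairs $(m,d)$ is $O(q^{-\eta}\log q)$, while over the pairs with $d=u_0m$ it is $O(\log q)$. The same holds for $(n,a)$, and the lemma follows.
\end{proof}

A \emph{profile} is a fixed smooth real function $P$ on $[0,\infty)$ that vanishes for $x\ge1-\eta$. For $s\in\{5/4,\,3\}$ put
\[
X(P,s)=\sum_m\frac{\mu_P(m)\lambda(m)}{\sqrt m}\int_{mq^{-s}}^{mq}\Phi(y)\frac{dy}y,
\]
where $\mu_P(m)=\mu(m)P(\log m/\log q)$ if $(m,\Pi)=1$, and $\mu_P(m)=0$ otherwise. By \eqref{Phi},
\begin{equation}\label{full}
X(P,3)=L_f(1/2)\sum_m\frac{\mu_P(m)\lambda(m)}{\sqrt m}+O(q^{-10}).
\end{equation}

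\begin{Le}\label{herm}
Let $F$ be a fixed local polynomial and $s=\min(s_1,s_2)$. Then $\E F\,X(P_1,s_1)\overline{X(P_2,s_2)}$ tends to
\[
\gamma_B\,\I(F|\Lambda|^2)\Big(P_1(0)P_2(0)+\int_0^1P_1'(x)P_2'(x)\min(1,s-x)\,dx\Big).
\]
\end{Le}

\begin{proof}
Take $F$ as in \eqref{basis}. By \eqref{mixed} and Lemma \ref{conv} the mean is $\theta_Fl_0^{-1/2}\Sigma+o(1)$, where
\[
\Sigma=\sum_{h\le q}\frac1h\sum_{m,n}\frac{\mu_{P_1}(hm)\mu_{P_2}(hn)}{mn}\,(A+A^*).
\]
Here $A$ and $A^*$ are the integrals of $U(x_1,x_2)$ and $(U-U_0)(x_1^*,x_2^*)$ over $y_1,y_2$.

Put $W(x)=\int_x^\infty w(t)\,dt/t$. Up to negligible terms $A=A(hmn)$, where
\[
A(v)=\sum_{t=1}^\infty\frac1t\,W(ta_0vq^{-s_1})\,W(tu_0vq^{-s_2}).
\]
This is a positive decreasing function. Since $W(x)=1+O(x)$ and $W$ decays exponentially, Euler summation gives
\[
A(v)=\log(q^s/v)+c_q+O\big((v/q^s)^{1/2}\big)\qquad(v\le q^s),
\]
with $c_q\ll1$ independent of $v$.

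The ranges of $x_1^*$ and $x_2^*$ do not depend on $m,n$. With $b_1=u_0$ and $b_2=a_0$,
\[
A^*=\sum_{t=1}^\infty\frac{W_h(t)}t-\int_0^\infty W_h(t)\frac{dt}t,\qquad
W_h(t)=\prod_{j=1}^2\Big(W\Big(\frac{tb_j}{hq^2}\Big)-W\Big(\frac{tb_jq^{s_j-1}}h\Big)\Big).
\]
As $W_h(t)\ll1$ and $tW_h'(t)\ll1$, the sum cancels the integral over $t\ge1$ up to $O(1)$. Hence $A^*=-\max(0,\log(q^{s-1}/h))+O(1)$.

Let $\varrho(v)=\prod_{p|v}(1-p^{-1/2})^{-1}$, so that $\sum_{h\le q}\varrho(h)^2/h\ll\log q$. The prime number theorem gives, for $j=0,1$ and an absolute $c>0$,
\[
\sum_{m\le M,\ (m,v)=1}\frac{\mu(m)(\log m)^j}m=-\frac{jv}{\varphi(v)}+O\big(\varrho(v)e^{-c\sqrt{\log M}}\big).
\]
Put $M_0=\exp((\log\log q)^3)$. By partial summation the terms of $\Sigma$ with $\max(m,n)>M_0$ contribute $o(1)$. In the other terms
\[
A+A^*=\log\min(q,q^s/h)-\log mn+c_q(h)+O(q^{-1/10}),\qquad c_q(h)\ll1.
\]
Let $(h,\Pi)=1$ and $x=\log h/\log q$. Taylor's formula for $P$ at $x$ yields
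\begin{align*}
\sum_{m\le M_0}\frac{\mu_P(hm)}m&=-\frac{\mu(h)h\Pi}{\varphi(h\Pi)}\,\frac{P'(x)}{\log q}+O\big(\varrho(h)(\log q)^{-3/2}\big),\\
\sum_{m\le M_0}\frac{\mu_P(hm)\log m}m&=-\frac{\mu(h)h\Pi}{\varphi(h\Pi)}\,P(x)+O\big(\varrho(h)(\log q)^{-1/2}\big).
\end{align*}
Consequently
\[
\Sigma=\frac{\Pi^2}{\varphi(\Pi)^2\log q}\sum_{(h,\Pi)=1}\frac{\mu^2(h)h}{\varphi(h)^2}
\Big(P_1'(x)P_2'(x)\min(1,s-x)-(P_1P_2)'(x)\Big)+o(1).
\]
The sum of $\mu^2(h)h/\varphi(h)^2$ over $h\le H$ prime to $\Pi$ is $\gamma_B\varphi(\Pi)\Pi^{-1}\log H+O(1)$. Partial summation and \eqref{local} finish the proof.
\end{proof}

\section{Estimates of bilinear forms}
In this section $u$ is any unit modulo $q$. The coefficients satisfy $|\alpha_m|,|\beta_n|\le1$ and are supported on integers $m\le N_1$, $n\le N_2$ prime to $q$. We write $N=N_1N_2$.

\begin{Le}\label{bil1}
If $N\le q^3$, then
\begin{multline*}
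\sum_{m,n}\frac{\alpha_m\beta_n}{\sqrt{mn}}\E\chi(u)\lambda(m)\lambda(n)
=\sum_n\frac{\alpha_n\beta_n}n\big(\delta_q(un-1)+(-1)^k\delta_q(un+1)\big)\\
+O\Big(q^\eps\Big(\frac{N}{q^3}+\frac{N_1+N_2}{q^2}\Big)^{1/2}\Big).
\end{multline*}
\end{Le}

\begin{proof}
Use \eqref{hecke}, and then \eqref{pet} with $un$ in place of $u$. The bounds $|S_{\pm un}|\le c$ and $J_{k-1}(x)\ll x$ show that the terms with $q\mid c$ give $O(Nq^{-3+\eps})$.

Consider the terms with $q\nmid c$ and $C\le c<2C$. We separate the variables by the absolutely convergent integral
\[
J_{k-1}(x)=\frac1{4\pi i}\int_{\Re v=-\sigma}\frac{\Gamma((k-1+v)/2)}{\Gamma((k+1-v)/2)}\Big(\frac x2\Big)^{-v}dv,\qquad\sigma\in\{\eps,1-\eps\}.
\]
Put $\widehat\alpha(t)=\sum_m\alpha_mm^{-(1+v)/2}e(mt)$, and define $\widehat\beta$ in the same way. By \eqref{split}, the factor of $S_{\pm un}(n,m;qc)$ modulo $q$ is $e(\pm\bar cumn/q)$ times a number of modulus one that does not depend on $m,n$. The $q\times q$ matrix $(e(\pm\bar cumn/q))$ has norm $\sqrt q$. So by Parseval's identity the sum over $m,n$ for given $c$ and $x$ is at most
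\[
\frac1{\sqrt q}\Big(\sum_{t\bmod q}\Big|\widehat\alpha\Big(\frac xc+\frac tq\Big)\Big|^2\Big)^{1/2}
\Big(\sum_{t\bmod q}\Big|\widehat\beta\Big(\frac{\overline{xq^2}}c+\frac tq\Big)\Big|^2\Big)^{1/2}.
\]
The points $x/c+t/q$ are spaced by at least $1/(4qC^2)$ modulo $1$. Cauchy's inequality and the large sieve bound the whole range by
\[
\frac{q^\eps}{q^{3/2}C}\min\Big(1,\frac{\sqrt N}{qC}\Big)(qC^2+N_1)^{1/2}(qC^2+N_2)^{1/2}
\ll q^\eps\Big(\frac{\sqrt N}{q^{3/2}}+\frac{\sqrt{N_1+N_2}}q\Big).\qedhere
\]
\end{proof}

\begin{Le}\label{bil2}
Let $N_1\le\sqrt q/2$, $N_2\le q^3$ and $(q\log^2q)^{-1}\le y\le q^{-1/2}$. Put $R=qy$, $D=\sqrt{Ny}$ and
\[
S=\sum_{m,n}\frac{\alpha_m\beta_n}{\sqrt{mn}}\E\chi(u)\lambda(mn)\Phi(y).
\]
Then
\begin{equation}\label{bil2.bound}
|S|^2\ll q^\eps\left(\frac{N_2}{q^2}\min\Big(1,\frac{N_1D}q\Big)+\frac Dq+\frac{N_1(N_1+R)}q\Big(1+\frac{N_2}{q^2}\Big)\right).
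\end{equation}
\end{Le}

\begin{proof}
The bound increases with $N_1$ and $N_2$, so we may assume that $m>N_1/2$ and $n>N_2/2$. By \eqref{hecke} and \eqref{poin}, with an admissible error $O(\sqrt Nq^{-2+\eps})$,
\[
S=\sum_{m,n}\frac{\alpha_m\beta_n}{mn}\sum_{d\equiv umn\ (q)}\Psi_{m,d}(n),\qquad
\Psi_{m,d}(n)=\sum_{\substack{|c|\le q^{100}\\(c,d)=1}}\psi_{mn}(c,d).
\]
Put
\[
Q=d^2+c^2R^2,\qquad\varpi=\frac{D^2}{D^2+Q},\qquad\xi=qm\,\Re\gamma(iy).
\]
Apart from a factor of modulus one independent of $n$,
\begin{equation}\label{shape}
\psi_{mn}(c,d)=w(mny/Q)\,e(n\xi/q).
\end{equation}
Thus $\psi_{mn}\ll\varpi$, and the terms with $Q<D^2q^{-\eps}$ are negligible. Since $D^2/R=N/q$, trivial estimation gives
\[
S\ll q^\eps\Big(\frac1N+\frac1q\Big)\Big(\min(1,Ny)+\frac Nq\Big).
\]
For $N\le q^{3/2}$ this is $O(q^{-1/2+\eps})$, which suffices. So let $N>q^{3/2}$. Then $N_2\ge q$ and $D\ge R$.

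\emph{1. Cauchy's inequality.} Let $S_\Delta$ be the part of $S$ with $\Delta\le|d|<2\Delta$. It involves $O(N_2\min(1,N_1\Delta/q))$ values of $n$. Take a fixed smooth $V\ge0$ with compact support in $(0,\infty)$ and $V\ge1$ on $[1/2,1]$. Then
\begin{equation}\label{cauchy}
|S_\Delta|^2\ll\frac{N_2}{N^2}\min\Big(1,\frac{N_1\Delta}q\Big)(\Sigma_0+\Sigma_1),
\end{equation}
where
\[
\Sigma_0+\Sigma_1=\sum_{m'd\equiv md'\ (q)}\Big|\sum_{n\equiv d\overline{um}\ (q)}V(n/N_2)\Psi_{m,d}(n)\overline{\Psi_{m',d'}(n)}\Big|
\]
and $\Sigma_0$ consists of the terms with $m'd=md'$.

Open the sums over $c,c'$ and apply Poisson summation in $n$ to \eqref{shape}. Each pair $c,c'$ contributes $O(\varpi\varpi'N_2/q)$, and it is negligible unless
\begin{equation}\label{close}
\|\xi-\xi'\|\le q^{1+\eps}/N_2.
\end{equation}
Here $\|\cdot\|$ is the distance to the nearest integer.

\emph{2. The sum $\Sigma_0$.} Put $Z=\max(D,\Delta)$ and suppose first that $\Delta\le q^{10}$. We claim that for any class $t$ modulo $q$
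\begin{equation}\label{norm}
\sum_{n\equiv t\ (q)}V(n/N_2)|\Psi_{m,d}(n)|^2\ll q^\eps\Big(\frac{N_2}q+Z\Big)\frac{D^4}{Z^2R\Delta}.
\end{equation}
By symmetry let $d>0$. Write $\delta=(m,d)$, $m=\delta m_0$, $d=\delta d_0$. Since $\gamma(iy)=b/d+iy/(d(d+icR))$ and $qbc\equiv-1\pmod d$,
\begin{gather*}
\psi_{mn}(c,d)=\frac{(2\pi mny)^{k/2}}{\Gamma(k/2)}\,e\Big(-\frac{m_0n\overline{qc}}{d_0}\Big)\Theta(c),\\
\Theta(c)=(d+icR)^{-k}\exp\Big(-\frac{2\pi mny}{d(d+icR)}\Big).
\end{gather*}
This formula defines $\psi_{mn}(c,d)$ for all $c$ prime to $d_0$. It still has the shape \eqref{shape}, with
\begin{equation}\label{freq}
\xi\equiv-\frac{m_0\bar c}{d_0}+O\Big(\frac{qD^2}{N_2\Delta\sqrt Q}\Big)\pmod1.
\end{equation}

Remove the condition $(c,\delta)=1$ by M\"obius inversion. We obtain $O(q^\eps)$ sums over $c\equiv0\pmod\nu$, where $\nu\mid\delta$ and $(\nu,d_0)=1$. Complete them, with negligible error, and split them into classes modulo $\nu d_0$. In the half-plane $\Im c<d/R$ the function $\Theta$ is holomorphic and bounded by $|d+icR|^{-k}$. Shifting the contour, we see that $\int\Theta(c)e(-xc)\,dc$ vanishes for $x\ge0$ and is $O(q^\eps e^{-\pi|x|d/R})$ for $x<0$. By Poisson summation, the sums with $\delta/\nu>Rq^\eps$ are therefore negligible. In the others $\nu d_0\ge q^{-\eps}\Delta/R$.

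Given $c$, conditions \eqref{close} and \eqref{freq} confine $c'$ to $O(1+q^{1+\eps}Z/N_2)$ classes modulo $\nu d_0$. The sum of $\varpi$ over $c$ in a class modulo $v$ is $O(D^2Z^{-2}(1+Z/(Rv)))$. We use this with $v=1$ for $c$ and with $v=\nu d_0$ for $c'$. The left side of \eqref{norm} is then
\[
\ll q^\eps\,\frac{N_2}q\Big(1+\frac{qZ}{N_2}\Big)\cdot\frac{D^2}{ZR}\cdot\frac{D^2}{Z\Delta},
\]
as claimed.

The equation $m'd=md'$ has $O(q^\eps N_1\Delta)$ solutions. So $\Sigma_0$ contributes to \eqref{cauchy} at most
\[
q^{-1+\eps}\min\Big(1,\frac{N_1Z}q\Big)\Big(\frac{N_2}q+Z\Big)\frac{D^2}{Z^2}.
\]
As $Z\ge D$, this is covered by the first two terms of \eqref{bil2.bound}. If $\Delta>q^{10}$, we neither complete the sums nor discard any $\nu$. This loses at most a factor $q$, which is harmless because $Z>q^{10}$ and $D\le q^2$.

\emph{3. The sum $\Sigma_1$.} Fix $m,m'$ and dyadic ranges $Q\asymp D^2Y^2$, $Q'\asymp D^2Y'^2$, where $Y,Y'\ge q^{-\eps}$. We shall show that the number of $(c,d,c',d')$ that occur in $\Sigma_1$ and satisfy \eqref{close} is
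\begin{equation}\label{count}
\ll q^\eps(YY')^2N_1(N_1+R)(1+N_2/q^2).
\end{equation}
Since $\varpi\varpi'\ll(YY')^{-2}$, this gives
\[
\Sigma_1\ll q^{-1+\eps}N_2N_1^3(N_1+R)(1+N_2/q^2),
\]
which leads to the last term of \eqref{bil2.bound}.

Write $\gamma=\left(\begin{smallmatrix}a&b\\qc&d\end{smallmatrix}\right)$, and let $j$ be the integer nearest to $\xi-\xi'$. Put
\[
A=\begin{pmatrix}m&0\\0&1\end{pmatrix}\begin{pmatrix}a&qb\\c&d\end{pmatrix},\qquad
A'=\begin{pmatrix}m'&j\\0&1\end{pmatrix}\begin{pmatrix}a'&qb'\\c'&d'\end{pmatrix},\qquad M=m'A'^{-1}A.
\]
The matrix $M$ is integral of determinant $mm'$, and
\begin{equation}\label{rel}
(c',d')M=m'(c,d),\qquad c'M_{12}+d'(M_{22}-m)=m'd-md'.
\end{equation}
In particular $M$ and $(c',d')$ determine $(c,d)$.

The points $A(iR)$ and $A'(iR)$ have real parts $\xi$ and $\xi'+j$. Their imaginary parts are of order $q/(N_2Y^2)$ and $q/(N_2Y'^2)$. By \eqref{close} their hyperbolic distance $\rho$ satisfies $\cosh\rho\ll q^\eps(YY')^2$. The squares of the entries of
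\[
\widetilde M=\begin{pmatrix}M_{11}&M_{12}/R\\RM_{21}&M_{22}\end{pmatrix}
\]
add up to $2mm'\cosh\rho$. So we may suppose that $\widetilde M$ has norm $\asymp N_1T$ for a dyadic $T$ with $1\le T\ll q^\eps YY'$. We also fix the greatest common divisor $\nu$ of $m'$ and the entries of $M$.

The number of such matrices $M$ is
\begin{equation}\label{matrices}
\ll q^\eps T^2N_1(N_1+R)/\nu.
\end{equation}
Indeed, if $M_{12}M_{21}\ne0$, there are $O((N_1T/\nu)^2)$ diagonals, and each allows $O(q^\eps)$ matrices. If $M_{12}M_{21}=0$, there are $O(q^\eps)$ diagonals, and each allows $O(N_1T(R+1/R)/\nu)$ matrices.

Call $M$ \emph{singular} if $M_{12}\equiv M_{22}-m\equiv0\pmod q$. In that case $M_{12}\ne0$. Otherwise $M_{22}$ divides $mm'\le q/4$, so $M_{22}=m$, and \eqref{rel} gives $m'd=md'$, which is excluded. Hence a singular $M$ allows $O(RN_1T/(q\nu))$ values of $M_{12}$ and $O(1+N_1T/R)$ values of $M_{21}$. These determine $M_{11}M_{22}$, which is congruent to $mm'$ and so is not zero. Thus for singular matrices the bound \eqref{matrices} improves by a factor $q$.

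Now fix $M$ and count the vectors $(c',d')$. The congruence $(c',d')M\equiv0\pmod{m'}$ defines a lattice of index at least $m'/\nu$, as the Smith normal form shows. If $M$ is not singular, the second relation in \eqref{rel} adds a non-trivial congruence modulo $q$, which multiplies the index by $q$. Moreover $v=(c'R,d')$ satisfies $|v|\ll DY'$ and $|v\widetilde M|\ll N_1DY$. So $(c',d')$ lies in a symmetric convex set of area
\[
\ll\frac{D^2YY'}{RT}=\frac{NYY'}{qT}.
\]
Such a set contains $O(1+\text{area}/\text{index})$ lattice points with coprime coordinates: either it contains two independent lattice vectors, or there are at most two such points. The number of $(c',d')$ is therefore
\[
\ll1+\frac{\nu N_2YY'}{q^2T}
\]
for non-singular $M$, and at most $q$ times this for singular $M$. Multiplying by the number of matrices and summing over $\nu$ and $T$, we obtain \eqref{count}.
\end{proof}

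\section{Moments without conjugation}

\begin{Le}\label{hol}
Let $F$ be a fixed local polynomial. Then $\E F\,X(P,3)\to P(0)\I(F\Lambda)$. Further,
\[
\E F\,X(P_1,s_1)X(P_2,s_2)\to P_1(0)P_2(0)\I(F\Lambda^2)
\]
in each of the following cases:

{\rm(a)} $s_2=5/4$;

{\rm(b)} $s_2=3$ and $P_2(x)=0$ for $x\ge1/2-\eta$.
\end{Le}

\begin{proof}
Take $F$ as in \eqref{basis}. By \eqref{Phi} we may restrict all integrals to $y\ge(q\log^2q)^{-1}$, and we may cut the series for $\Phi(y)$ at $r\le y^{-1}\log^2q$. Then
\begin{equation}\label{dirichlet}
X(P,s)=\sum_{m,r}\mu_P(m)v(m,r)\frac{\lambda(m)\lambda(r)}{\sqrt{mr}},
\end{equation}
where $0\le v\le1$, $r\le q\log^4q$ and $mr\le q^s\log^2q$. For fixed $r$ we have $v(1,r)\to1$, and for $s=3$ the weight $v$ does not depend on $m$.

The terms with $q\mid r$ contribute $O(q^{-\eta/2+\eps})$ for every $f$. Let $X^\circ(P,s)$ be the sum of the other terms. As $\E|X(P_1,s_1)|^2\ll1$ by Lemma \ref{herm}, we may replace $X(P,3)$ by $X^\circ(P,3)$ and $X(P_2,s_2)$ by $X^\circ(P_2,s_2)$.

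Say that an expression has \emph{length} $\ell$ if it has the form
\[
\sum_{h\le q^{O(1)}}\frac{\chi(uh)}h\sum_{n\le q^{\ell+\eps}}\frac{\beta_{h,n}\lambda(n)}{\sqrt n},\qquad q\nmid hn,\quad\beta_{h,n}\ll q^\eps,
\]
with a fixed positive rational $u$. By \eqref{hecke} lengths add under multiplication, and $F$ has length $0$. The sum $X^\circ(P,3)$ has length $2-\eta$. The sum $X^\circ(P_2,s_2)$ has length $5/4$ in case (a) and $3/2-\eta$ in case (b).

Put $y_0=q^{-3/4}$ in case (a) and $y_0=q^{-1/2}$ in case (b). Write $X(P_1,s_1)=X'+X''$, where $X'$ comes from $y\ge y_0$. Then $X'$ is also of the form \eqref{dirichlet}, with $r<q$. Its length is $7/4-\eta$ in case (a) and $3/2-\eta$ in case (b).

Each of the products $F\cdot X^\circ(P,3)$ and $FX'\cdot X^\circ(P_2,s_2)$ has two factors of length at most $2-\eta$, and total length at most $3-\eta$. So the error terms of Lemma \ref{bil1} add up to $O(q^{-\eta/2+\eps})$. The main terms have weights $O(q^\eps/(h_1h_2n))$ and satisfy $uh_1h_2n\equiv\pm1\pmod q$. Those with $uh_1h_2n\ne1$ have $h_1h_2n\gg q$ and contribute $O(q^{-1+\eps})$. Those with $uh_1h_2n=1$ give, by orthogonality of characters, exactly the mean of the same product over $\prod_{p\ne q}U(2)$.

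We compute this mean from \eqref{dirichlet}. For $p>B$, invariance under the scalar matrices of $U(2)$ kills every term in which $p$ divides one of the variables $m,r$. Hence all $m$ equal $1$ and all $r$ divide a power of $\Pi$. By dominated convergence the two means tend to $P(0)\I(F\Lambda)$ and $P_1(0)P_2(0)\I(F\Lambda^2)$.

It remains to treat $X''$. For each $y\le y_0$ we must bound
\[
\E\Phi(y)\,F\,X^\circ(P_2,s_2)\sum_{m\le yq^{s_1}}\frac{\mu_{P_1}(m)\lambda(m)}{\sqrt m}.
\]
In case (a) the factor after $\Phi(y)$ has length $9/4-\eta$. We apply Lemma \ref{bil2} with
\[
N_1=1,\qquad N_2=q^{9/4-\eta+\eps},\qquad R\le q^{1/4},\qquad D\le q^{3/4}.
\]
In case (b) this factor is the product of $\sum_m\mu_{P_2}(m)\lambda(m)m^{-1/2}$ and an expression of length $2-\eta$. We multiply out by \eqref{hecke}. For each value $h$ of the common divisor we get a bilinear form with weight $1/h$, and we apply Lemma \ref{bil2} with
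\[
N_1=q^{1/2-\eta},\qquad N_2=q^{2-\eta+\eps},\qquad R\le q^{1/2},\qquad D\le q^{1-\eta+\eps}.
\]
In both cases the bound is $O(q^{-\eta/2+\eps})$. Integration over $y$ costs only a logarithm.
\end{proof}

\section{Proof of Theorem \ref{th1}}
Put
\[
\rho(f)=\frac1{|H_k(q)|\,\omega_f},\qquad\rho_B=\sum_{n\le B}\frac{\chi(n)\overline\lambda(n^2)}n.
\]
Then $\E\rho=1$, and $\rho_B$ is a local polynomial.

\begin{Le}\label{weights}
We have $\limsup_{q\to\infty}\E|\rho-\rho_B|^2\le1/B$.
\end{Le}

\begin{proof}
Let $\mathcal D(s)=\sum_{q\nmid n}\chi(n)\overline\lambda(n^2)n^{-s}$. By the Rankin--Selberg formula, $\sum|\lambda(n)|^2n^{-s}$ has residue $24/((k-1)(q^2-1)\omega_f)$ at $s=1$. With \eqref{mixed} this gives $\rho(f)=(1+o(1))\mathcal D(1)$, uniformly in $f$.

Up to the Euler factor at $q$ we have $\mathcal D(s)=L(s,\mathrm{Ad}f)/\zeta(2s)$. The adjoint $L$-function is entire (see \cite{GJ}; for a CM form it is a product of $L$-functions of non-trivial Hecke characters), and its conductor is $O(q^2)$. Shifting a contour to $\Re s=1/2+\eps$ and using the convexity bound, we obtain
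\[
\mathcal D(1)=\sum_{n\le q^{5/4+\eps},\ q\nmid n}\frac{\chi(n)\overline\lambda(n^2)}n\exp(-nq^{-5/4})+O(q^{-1/8+\eps}).
\]
In \eqref{pet} use \eqref{split} and Weil's bound when $q\nmid c$, and the trivial bound when $q\mid c$. For $n,r$ in the above range this gives
\[
\E\chi(n\bar r)\overline\lambda(n^2)\lambda(r^2)=\delta_{n,r}+O\big(q^\eps(\sqrt{nr}\,q^{-3/2}+nrq^{-3})\big).
\]
Therefore $\E|\mathcal D(1)-\rho_B|^2\le\sum_{n>B}n^{-2}+o(1)$, and the lemma follows.
\end{proof}

By the Peter--Weyl theorem there is a real local polynomial $F$ with $|\rho_B|\le F\le|\rho_B|+B^{-1/2}$ on $G$. Let $\mathcal V$ be the set of $f$ with $L_f(1/2)=0$. Lemma \ref{weights} gives
\begin{equation}\label{natural}
\I(F)\le1+2B^{-1/2},\qquad
\frac{|\mathcal V|}{|H_k(q)|}=\E\rho\mathbf 1_{\mathcal V}\le\E F\mathbf 1_{\mathcal V}+B^{-1/2}+o(1).
\end{equation}

Let $P$ be smooth, with $P(0)=1$, $P(1)=0$ and $P'$ compactly supported in $(0,1/2)\cup(1/2,1)$. Write $P=P_1+P_2$, where $P_1(1)=P_2(1)=0$ and $P_1'$, $P_2'$ are the restrictions of $P'$ to these two intervals. For small $\eta$ all three functions are profiles, and $P_1(x)=0$ for $x\ge1/2-\eta$. Put
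\begin{gather*}
X=\frac{X(P,3)}\Lambda,\qquad Y=\frac{X(P_1,3)+X(P_2,5/4)}\Lambda,\\
J=\int_0^1P'(x)^2dx,\qquad J_1=\int_0^{1/2}P'(x)^2dx+\int_{1/2}^1\Big(\frac54-x\Big)P'(x)^2dx.
\end{gather*}
Apply Lemma \ref{herm} to the local polynomial $F/|\Lambda|^2$. Since $P_1'P_2'=0$,
\[
\E F|X|^2\to\gamma_B(1+J)\I(F),\qquad \E FX\overline Y,\ \E F|Y|^2\to\gamma_B(1+J_1)\I(F).
\]
Every term of $XY$ and of $Y^2$ has a factor $X(P_2,5/4)$ or $X(P_1,3)$. So Lemma \ref{hol} gives
\[
\E FX,\ \E FXY,\ \E FY^2\to\I(F).
\]
Now
\[
(\Re X)^2\le(\Re X)^2+(\Im(X-Y))^2=|X|^2-\Re(X\overline Y)+\tfrac12|Y|^2+\Re(XY)-\tfrac12\Re(Y^2).
\]
Since $F\ge0$ and $\gamma_B\ge1$, it follows that
\[
\limsup_{q\to\infty}\E F(\Re X)^2\le\gamma_B(1+J_0)\I(F),\qquad J_0=J-\frac{J_1}2=\int_0^1\sigma(x)P'(x)^2dx.
\]
Here $\sigma(x)=1/2$ for $x<1/2$ and $\sigma(x)=3/8+x/2$ for $x>1/2$.

By \eqref{full}, $X=o(1)$ uniformly on $\mathcal V$. Hence $\mathbf 1_{\mathcal V}\le(1-t\,\Re X)^2+o(1)$ for any fixed real $t$. Taking $1/t=\gamma_B(1+J_0)$, we get
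\[
\limsup_{q\to\infty}\E F\mathbf 1_{\mathcal V}\le\Big(1-\frac1{\gamma_B(1+J_0)}\Big)\I(F).
\]
Insert this in \eqref{natural} and let $B\to\infty$. As $\gamma_B\to1$, the proportion of forms with $L_f(1/2)\ne0$ has lower limit at least $1/(1+J_0)$.

Finally,
\[
I=\int_0^1\frac{dx}{\sigma(x)}=1+2\log\frac75.
\]
We can choose $-P'$ arbitrarily close to $1/(I\sigma)$ in $L^2(0,1)$. Then $J_0$ is arbitrarily close to $1/I$. Since $I/(1+I)=\varkappa$, Theorem \ref{th1} is proved.

\section{Proof of Theorem \ref{th2}}
The variety $J_1(q)$ has dimension $|H_2(q)|$. It is isogenous over $\mathbb Q$ to the product of the abelian varieties $A_f$, one for each Galois orbit in $H_2(q)$, and $\dim A_f$ is the size of the orbit.

By Shimura \cite{Sh}, the condition $L_f(1/2)\ne0$ is constant on each orbit. It is therefore equivalent to $L(A_f,1)\ne0$. By Kato \cite[Corollary 14.3]{Ka}, $L(A_f,1)\ne0$ implies that $A_f(\mathbb Q)$ is finite. Let $A$ be the product of these factors. Its dimension is the number of $f\in H_2(q)$ with $L_f(1/2)\ne0$, and Theorem \ref{th1} with $k=2$ completes the proof.

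\end{document}
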